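\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{chngcntr}
\usepackage[colorlinks=true]{hyperref}

\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\newcommand{\cO}{\mathscr{O}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\RHom}{\mathbf{R}\mathcal{H}om}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\DR}{DR}
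\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Hodge filtration on local cohomology]{Hodge filtration on local cohomology, generation level, and associated primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal bound for the generation level of the Hodge filtration on all local cohomology modules of a smooth complex variety along an arbitrary closed subset, and improve it in the presence of higher rational singularities. The same method bounds the denominators of socle elements of local cohomology over any regular local ring containing $\QQ$. It follows that over a regular $\QQ$-algebra of finite Krull dimension, excellent or not, local cohomology modules have finitely many associated primes.
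\end{abstract}

\maketitle

\section{Introduction}

Let $Z$ be a proper closed subset of a smooth, irreducible complex variety $X$ of dimension $n$. Each local cohomology sheaf $\cH^q_Z(\cO_X)$ is a $\cD_X$-module underlying a mixed Hodge module. It is therefore the union of the coherent subsheaves $F_0\subseteq F_1\subseteq\cdots$ that form its Hodge filtration. One says that this filtration is \emph{generated at level $\ell$} if
$$F_{p+1}=F_1\cD_X\cdot F_p\quad\text{for all}\quad p\geq \ell,$$
where $F_1\cD_X$ consists of the differential operators of order at most $1$. An explicit such $\ell$ reduces questions about local cohomology to questions about a known, finite list of coherent sheaves.

For hypersurfaces, bounds were obtained by Saito \cite{Saito-HF} and by Musta\c t\u a and Popa \cite{MP1}, \cite{MP2}, and for local complete intersections by Chen, Dirks, and Musta\c t\u a \cite{CDM}. In these cases there is a single nonzero local cohomology module. For arbitrary $Z$, Musta\c t\u a and Popa \cite{MP3} used a log resolution to show that the filtration on $\cH^q_Z(\cO_X)$ is generated at level $n-q$, provided that $\cH^j_Z(\cO_X)=0$ for all $j>q$. This left open the problem of bounding the generation level on the remaining modules. It has been computed in special cases, for instance for determinantal varieties \cite{Perlman} and for secant varieties \cite{CDOR}. In this paper we solve the problem in general.

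\medskip
\noindent
{\bf Arbitrary closed subsets.}
No hypothesis on $Z$ or on $q$ turns out to be needed, and the correct bound is smaller by one than that in \cite{MP3}.

\begin{introthm}\label{main}
For every $q$ with $1\leq q\leq n-1$, the Hodge filtration on $\cH^q_Z(\cO_X)$ is generated at level $n-q-1$.
\end{introthm}

The module $\cH^n_Z(\cO_X)$ only sees the isolated points of $Z$, and its filtration is generated at level $0$. The bound in Theorem~\ref{main} is optimal: for the cone over an abelian variety, it is attained for all $q$ between the codimension and $n-2$ simultaneously; see Example~\ref{example}.

To state a consequence, we introduce some notation. Given a Noetherian ring $R$ and generators $f=(f_1,\ldots,f_m)$ of an ideal $I$, the module $H^q_I(R)$ is computed by the \v{C}ech complex with terms $\bigoplus_{|J|=q}R[1/f_J]$, where $f_J=\prod_{j\in J}f_j$. For $k\geq 1$, we denote by
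$$N^q_k(f;R)\subseteq H^q_I(R)$$
the set of classes of cocycles of the form $(a_J/f_J^k)_J$, with $a_J\in R$. These are \emph{finitely generated} submodules, which increase with $k$.

\begin{introcor}\label{presentation}
Let $1\leq q\leq n-1$ and write $F_p=F_p\cH^q_Z(\cO_X)$.
\begin{enumerate}
\item[i)] The truncated Spencer complex
$$0\to \cD_X\otimes\wedge^{n-q}\cT_X\otimes F_0\to\cdots\to\cD_X\otimes\cT_X\otimes F_{n-q-1}\to\cD_X\otimes F_{n-q}$$
is a resolution of $\cH^q_Z(\cO_X)$. Here $\cT_X$ is the tangent sheaf.
\item[ii)] If $X=\Spec R$ and $Z$ is defined by $I=(f_1,\ldots,f_m)$, then $H^q_I(R)$ is generated as a $\cD$-module by $N^q_{n-q}(f;R)$.
\end{enumerate}
\end{introcor}

\medskip
\noindent
{\bf Higher rational singularities.}
The bound improves when $Z$ has mild singularities. Suppose that $Z$ is irreducible, of dimension $d$, and let $\DB^p_Z$ be its Du Bois complexes. For $k\geq 0$, we consider the condition
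\begin{itemize}
\item[$(R_k)$] For $0\leq p\leq k$, the complex $\DB^p_Z$ has cohomology only in degree $0$, and the duality morphism $\DB^p_Z\to\RHom(\DB_Z^{d-p},\omega_Z^{\bullet}[-d])$ is an isomorphism.
\end{itemize}
The duality morphism is recalled in \S\ref{scn:rational}; the two halves of the condition are studied in \cite{SVV}, \cite{PP}, and \cite{DOR}. Varieties with rational singularities satisfy $(R_0)$, and $k$-rational local complete intersections satisfy $(R_k)$.

\begin{introthm}\label{rational}
If $Z$ satisfies $(R_k)$, then for every $q$ the Hodge filtration on $\cH^q_Z(\cO_X)$ is generated at level $\max\{n-q-k-2,\,0\}$.
\end{introthm}

By \cite{CDM}, a local complete intersection of codimension $r$ is $k$-rational precisely when its minimal exponent satisfies $\widetilde{\alpha}(Z)>k+r$. Theorems~\ref{main} and \ref{rational} thus extend to arbitrary subvarieties the bound $n-1-\lceil\widetilde{\alpha}(Z)\rceil$ of \cite{MP2} and \cite{CDM}.

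\medskip
\noindent
{\bf Regular rings.}
The exponent in Corollary~\ref{presentation} depends neither on the number of equations, nor on their complexity. A bound with the same uniformity holds for rings on which no Hodge filtration is defined.

\begin{introthm}\label{socle}
Let $(R,\fm)$ be a regular local ring of dimension $h$ containing $\QQ$, and let $I=(f_1,\ldots,f_m)$. Every element of $H^q_I(R)$ annihilated by $\fm$ lies in $N^q_k(f;R)$, where $k=\max\{h-q,1\}$.
\end{introthm}

\begin{introcor}\label{ass}
If $R$ is a regular Noetherian ring containing $\QQ$, then for every ideal $I$ and all integers $q$ and $h$, the module $H^q_I(R)$ has finitely many associated primes of height at most $h$. In particular, if $R$ has finite Krull dimension, then $H^q_I(R)$ has finitely many associated primes.
\end{introcor}

Lyubeznik conjectured this finiteness for all regular rings. It was proved in positive characteristic by Huneke and Sharp \cite{HS}, and in equal characteristic zero by Lyubeznik \cite{Lyubeznik} for local rings and for algebras of finite type over a field. For excellent regular $\QQ$-algebras there are partial results of Puthenpurakal \cite{Puthenpurakal}, and Murayama \cite{Murayama} announced a proof when such a ring has finite Krull dimension, using perverse sheaves and N\'eron--Popescu desingularization. We use the latter as well. Excellence plays no role here because Theorem~\ref{socle} can be checked after completing at one prime at a time. Our argument does not settle the conjecture for rings of infinite Krull dimension.

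\medskip
\noindent
{\bf Subquotients.}
The generation results above are deduced from the following more precise statement, which applies for example to all steps of the weight filtration.

\begin{introthm}\label{subquotient}
Let $1\leq q\leq n-1$, and let $M$ be a subquotient of $\cH^q_Z(\cO_X)$ in the category of mixed Hodge modules. If $F_{p-1}M=0$, then the Hodge filtration on $M$ is generated at level $n-q-p-1$.
\end{introthm}

The idea of bounding the generation level by duality is due to Saito \cite[Lemma~2.5]{Saito-ML}. Its refinement in terms of $\mathcal{E}xt$ sheaves, for self-dual modules, is due to Musta\c t\u a and Popa \cite{MP2}. Local cohomology is not self-dual, but its composition factors are, and we apply duality to each of them. The resulting bound improves as the weight of the factor grows. For the factors of the lowest possible weight, the missing step is gained by showing that their supports are large.

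\section{Preliminaries}

\subsection{Filtrations and duality}\label{scn:duality}
We use the theory of mixed Hodge modules from \cite{Saito-MHP} and \cite{Saito-MHM}, and denote a mixed Hodge module and its underlying filtered left $\cD_X$-module by the same letter. The corresponding right module is filtered by $F_{p-n}(\omega_X\otimes M)=\omega_X\otimes F_pM$. Thus $\QQ^H_X[n]$, which has weight $n$, corresponds to $\cO_X$ with $F_{-1}=0$ and $F_0=\cO_X$. Tate twists satisfy $F_p(M(a))=F_{p-a}M$. Morphisms are strict, so each functor $M\mapsto F_pM$ is exact.

For an integer $\ell$, we put $C_\ell(M)=\Gr^F_{\ell-n}\DR(M)$. This is the complex of coherent sheaves
$$C_\ell(M)=\omega_X\otimes\big[\wedge^n\cT_X\otimes\Gr^F_{\ell-n}M\to\cdots\to\cT_X\otimes\Gr^F_{\ell-1}M\to\Gr^F_\ell M\big],$$
in degrees $-n,\ldots,0$. The filtration on $M$ is generated at level $\ell_0$ if and only if $\cH^0C_\ell(M)=0$ for all $\ell>\ell_0$. The functor $C_\ell$ is exact, hence both the acyclicity of $C_\ell(M)$ and the vanishing of $\cH^0C_\ell(M)$ are preserved under extensions.

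The functors $C_\ell$ extend to the derived category of mixed Hodge modules. If $K$ is an object of this category and $F_{\ell-1}\cH^jK=0$ for all $j$, then strictness gives $\cH^jC_\ell(K)\simeq\omega_X\otimes F_\ell\cH^jK$. By induction on $\ell$, we obtain
\begin{equation}\label{eq:lowest}
C_\ell(K)\ \text{acyclic for all}\ \ell\leq k\quad\Longleftrightarrow\quad F_k\cH^jK=0\ \text{for all}\ j.
\end{equation}

The duality functor $\DD$ is compatible with Grothendieck duality \cite[\S2.4]{Saito-MHP}; in our indexing, this reads
\begin{equation}\label{eq:dual}
C_\ell(\DD K)\simeq\RHom\big(C_{2n-\ell}(K),\omega_X[n]\big).
\end{equation}
If $L$ is pure of weight $w$, then a polarization gives $\DD L\simeq L(w)$, so that
\begin{equation}\label{eq:selfdual}
C_\ell(L)\simeq\RHom\big(C_{2n-w-\ell}(L),\omega_X[n]\big).
\end{equation}

Recall also that mixed Hodge modules have finite length and that pure ones are semisimple. A simple one is pure and has strict support; in particular, it has no nonzero $\cD_X$-submodule with smaller support. Finally, by \cite[\S4.5]{Saito-MHM}, if $M$ has weights $\leq w$ and $M'$ has weights $\geq w'$, then
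\begin{equation}\label{eq:ext}
\Ext^i(M,M')=0\quad\text{for}\quad i>w-w'.
\end{equation}

\subsection{Local cohomology}\label{scn:lc}
If $i\colon Z\hookrightarrow X$ is the inclusion, then as a mixed Hodge module
$$\cH^q_Z(\cO_X)=\cH^q\big(i_*i^!\QQ^H_X[n]\big).$$
Since $i^!$ and $i_*$ do not lower weights \cite[\S4.5]{Saito-MHM}, this module has weights $\geq n+q$.

Suppose that $X=\Spec R$ and that $Z$ is defined by $f=(f_1,\ldots,f_m)$. The \v{C}ech complex underlies a complex of mixed Hodge modules representing $i_*i^!\QQ^H_X[n]$; see \cite[\S4.4]{Saito-MHM}. By strictness, every section of $F_p\cH^q_Z(\cO_X)$ is the class of a cocycle with components in $F_pR[1/f_J]$. For every nonzero $g\in R$, we have $F_{-1}R[1/g]=0$ and $F_pR[1/g]\subseteq R\cdot g^{-p-1}$ for $p\geq 0$, by \cite[Proposition~0.9]{Saito-B}. Therefore
\begin{equation}\label{eq:pole}
F_{-1}\cH^q_Z(\cO_X)=0\quad\text{and}\quad \Gamma\big(X,F_p\cH^q_Z(\cO_X)\big)\subseteq N^q_{p+1}(f;R)\quad\text{for}\quad p\geq 0.
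\end{equation}

For an arbitrary homomorphism of Noetherian rings $R\to S$, the induced map on local cohomology takes $N^q_k(f;R)$ to $N^q_k(f;S)$. If $R\to S$ is flat, then $N^q_k(f;S)=N^q_k(f;R)\otimes_RS$, since images, kernels, and finite intersections commute with flat base change.

\subsection{Modules with smooth support}\label{scn:smooth}
Let $\iota\colon V\hookrightarrow X$ be a smooth subvariety of dimension $s$ and codimension $h$. Every mixed Hodge module $M$ supported on $V$ is of the form $\iota_*\cV$, for a mixed Hodge module $\cV$ on $V$. We denote by $M_0\subseteq M$ the subsheaf annihilated by the ideal of $V$, with the induced filtration. Locally $M_0$ is isomorphic to $\cV$, up to a shift of the filtration, so the functors $M\mapsto F_pM_0$ are exact. If $V$ is defined by local coordinates $x_1,\ldots,x_h$, then
$$F_pM=\bigoplus_{\nu\in\mathbf{N}^h}\partial_x^{\nu}\,F_{p-|\nu|}M_0.$$
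The characteristic variety $\Ch(M)$ consists of the covectors along $V$ whose restriction to $V$ lies in $\Ch(\cV)$.

Suppose now that $M$ is pure of weight $w$ and that $\cV$ is coherent over $\cO_V$. In this case $\cV$ is a variation of Hodge structure of weight $w-s$ by \cite[Lemme~5.1.10]{Saito-MHP}. In terms of its decreasing Hodge filtration, we have locally
\begin{equation}\label{eq:index}
\Gr^F_\ell M_0\simeq\Gr_F^{h-\ell}\cV.
\end{equation}
For example, $\cH^h_V(\cO_X)$ corresponds to the constant variation of type $(h,h)$. Hodge symmetry now gives
\begin{equation}\label{eq:symmetry}
\Gr^F_\ell M_0\neq 0\quad\Longleftrightarrow\quad\Gr^F_{2h+s-w-\ell}M_0\neq 0.
\end{equation}

\section{Main results}

\subsection{Generation level for the composition factors}
We begin by recording what the duality criteria of \cite{Saito-ML} and \cite{MP2} give for a simple Hodge module.

\begin{proposition}\label{simple}
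Let $L$ be a simple Hodge module of weight $w$ on $X$, with $F_{p-1}L=0$. Then $C_\ell(L)$ is acyclic for $\ell>2n-w-p$. If the support of $L$ has positive dimension, then we also have $\cH^0C_{2n-w-p}(L)=0$.
\end{proposition}

\begin{proof}
The complex $C_j(L)$ is zero for $j<p$, so the first assertion follows from (\ref{eq:selfdual}). The complex $C_p(L)$ is the sheaf $\omega_X\otimes F_pL$ placed in degree $0$, hence (\ref{eq:selfdual}) also gives
$$\cH^0C_{2n-w-p}(L)\simeq\mathcal{E}xt^n_{\cO_X}(F_pL,\cO_X).$$
By local duality, the stalk of this sheaf at a closed point $x$ is zero unless $F_pL$ has a nonzero section supported at $x$. The sections of $L$ supported at $x$ form a $\cD_X$-submodule, which vanishes when $L$ has strict support of positive dimension.
\end{proof}

The next lemma allows us to use the second assertion exactly when it is needed.

\begin{lemma}\label{support}
If $L$ is a composition factor of $\cH^q_Z(\cO_X)$ of weight $n+q$, then $\dim\Supp(L)\geq n-q$.
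\end{lemma}

\begin{proof}
Put $K=i_*i^!\QQ^H_X[n]$. Since $\cH^qK$ has weights $\geq n+q$, its submodule $W_{n+q}\cH^qK$ is pure, hence semisimple. We thus have an embedding $L\hookrightarrow\cH^qK$, which gives a morphism $L[-q]\to\tau_{\geq q}K$. The obstruction to lifting it to $K$ lies in $\Hom(L[-q],(\tau_{<q}K)[1])$. This group vanishes, because for $j<q$ the module $\cH^jK$ has weights $\geq n+j$, and so
$$\Ext^{q-j+1}(L,\cH^jK)=0$$
by (\ref{eq:ext}). We obtain a morphism $L[-q]\to K$ that is injective on $\cH^q$.

The underlying morphism of constructible complexes is nonzero, being injective on the $q$-th perverse cohomology. As $L$ is supported on $Z$, adjunction gives a nonzero morphism $L_{\QQ}[-q]\to\QQ_X[n]$, where $L_{\QQ}$ is the perverse sheaf underlying $L$. Its Verdier dual is a nonzero element of $H^{q-n}(X,\DD L_{\QQ})$. If $s=\dim\Supp(L)$, then the perverse sheaf $\DD L_{\QQ}$ has no cohomology sheaves in degrees $<-s$. Therefore $q-n\geq -s$.
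\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorems~\ref{subquotient} and \ref{main}]
Let $L$ be a composition factor of $M$ and let $w\geq n+q$ be its weight. We have $F_{p-1}L=0$ by strictness. Proposition~\ref{simple} shows that $C_\ell(L)$ is acyclic for $\ell>n-q-p$, and also for $\ell=n-q-p$ if $w>n+q$. If $w=n+q$, then $\dim\Supp(L)\geq n-q>0$ by Lemma~\ref{support}, and the proposition gives $\cH^0C_{n-q-p}(L)=0$. Passing to successive extensions, we conclude that
\begin{equation}\label{eq:acyclic}
C_\ell(M)\ \text{is acyclic for}\ \ell>n-q-p,\quad\text{and}\quad\cH^0C_{n-q-p}(M)=0.
\end{equation}
This proves Theorem~\ref{subquotient}. By (\ref{eq:pole}), we may take $M=\cH^q_Z(\cO_X)$ and $p=0$, which gives Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{presentation}]
Let $M=\cH^q_Z(\cO_X)$. Its Spencer resolution $\cD_X\otimes\wedge^{\bullet}\cT_X\otimes M$ is the union of the subcomplexes $S_\ell$ with terms $\cD_X\otimes\wedge^j\cT_X\otimes F_{\ell-j}M$, and we have
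$$S_\ell/S_{\ell-1}\simeq\cD_X\otimes_{\cO_X}\big(\omega_X^{-1}\otimes C_\ell(M)\big).$$
Since $\cD_X$ is flat over $\cO_X$, this quotient is acyclic for $\ell>n-q$ by (\ref{eq:acyclic}). Hence $S_{n-q}$ is a resolution of $M$, which is i). Assertion ii) follows from Theorem~\ref{main} and (\ref{eq:pole}).
\end{proof}

\begin{example}\label{example}
Let $Y\subset\mathbf{P}^{n-1}$ be an abelian variety of dimension $g\geq 1$, and let $Z\subset X=\CC^n$ be the cone over $Y$, with vertex $\iota\colon\{0\}\hookrightarrow X$. Fix $j$ with $2\leq j\leq g+1$ and put $q=n-j$. By the Gysin sequence and the hard Lefschetz theorem, the Hodge structure $H=H^{j-1}(Z\smallsetminus\{0\},\QQ)$ is isomorphic to the primitive cohomology of $Y$ in degree $j-1$. In particular, $H^{j-1,0}\neq 0$.

The direct image of $\QQ^H_{Z\smallsetminus\{0\}}$ on $Z$ has no cohomology in degrees $\leq g$, so comparing it with $\QQ^H_Z$ gives an injection $\iota_*H\hookrightarrow\cH^j(i_*\QQ^H_Z)$. Dually, we obtain a surjection
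$$\cH^q_Z(\cO_X)\to M:=\iota_*H^{\vee}(-n).$$
It follows from (\ref{eq:index}) that $\Gr^F_{j-1}M_0\neq 0$, hence the filtration on $M$ is not generated at level $j-2$. The generation level of $\cH^q_Z(\cO_X)$ is thus exactly $n-q-1$, for all $q$ with ${\rm codim}_X(Z)\leq q\leq n-2$.
\end{example}

\subsection{Proof of Theorem~\ref{rational}}\label{scn:rational}
Let $Z$ be irreducible, of dimension $d$ and codimension $r$. We consider
$$P=i_*\QQ^H_Z[d](-r),\qquad L=i_*\IC^H_Z(-r),\qquad P'=i_*i^!\QQ^H_X[n+r].$$
The module $L$ is simple, of weight $n+r$, and $P'\simeq(\DD P)(-n-r)$. We have $\cH^jP=0$ for $j>0$, while $\cH^jP'=\cH^{r+j}_Z(\cO_X)$ vanishes for $j<0$. Composing the canonical morphism $P\to L$ with its dual, we obtain
$$\varphi\colon P\to L\to P',$$
which is self-dual up to sign. The induced map $L\to\cH^r_Z(\cO_X)$ is injective, being an isomorphism along the smooth locus of $Z$.

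By \cite{Saito-MHC}, we have $C_{d-p}(P)\simeq\DB^p_Z[d-p]$, and by (\ref{eq:dual}) the complex $C_\ell(P')$ is the Grothendieck dual of $C_{d-\ell}(P)$. The duality morphism in $(R_k)$ is $C_{d-p}(\varphi)[p-d]$.

The first step of the proof below is known, see \cite{PP} and \cite{DOR}; we include the short argument. The last step is a version of the argument by which the top cohomology of Du Bois complexes is shown to vanish in \cite{PSV}.

\begin{proof}[Proof of Theorem~\ref{rational}]
We may assume that $d>0$ and $q\leq n-1$. By $(R_k)$ and the self-duality of $\varphi$, the morphism $C_p(\varphi)$ is an isomorphism for $0\leq p\leq k$. The same holds for $p<0$, when both sides vanish. Applying (\ref{eq:lowest}) to the cone of $\varphi$, we see that $F_k\cH^jP\to F_k\cH^jP'$ is bijective for all $j$. Since $\varphi$ factors through $L$, this gives
\begin{equation}\label{eq:HRH}
F_k\big(\cH^r_Z(\cO_X)/L\big)=0\quad\text{and}\quad F_k\cH^q_Z(\cO_X)=0\quad\text{for}\quad q>r.
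\end{equation}
Theorem~\ref{subquotient}, with $p=k+1$, now gives the required bound for $\cH^r_Z(\cO_X)/L$ and for all $\cH^q_Z(\cO_X)$ with $q>r$. It remains to show that
$$\cH^0C_\ell(L)=0\quad\text{for}\quad\ell\geq\max\{d-k-1,1\}.$$

By (\ref{eq:HRH}) and (\ref{eq:lowest}), we have $C_p(L)\simeq C_p(P')$ for $p\leq k$. Dualizing, we get
$$C_\ell(L)\simeq\DB^{d-\ell}_Z[\ell]\quad\text{for}\quad\ell\geq d-k.$$
By $(R_k)$, this complex has cohomology only in degree $-\ell$. This leaves the single value $\ell_0=d-k-1$, in the case when $\ell_0\geq 1$.

In this case $\cH^{-1}C_\ell(L)=0$ for all $\ell>\ell_0$. We pass to the analytic topology and consider the subcomplex $G=F_{\ell_0-n}\DR(L)$. The quotient $\DR(L)/G$ has an exhaustive filtration with graded pieces $C_\ell(L)$, for $\ell>\ell_0$, so it has no cohomology in degree $-1$. Hence $\cH^0G$ injects into $\cH^0\DR(L)$. The latter sheaf is zero, since $\DR(L)$ is the intersection complex of a variety of positive dimension. As $\cH^0C_{\ell_0}(L)$ is a quotient of $\cH^0G$, it vanishes too.
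\end{proof}

\subsection{Proof of Theorem~\ref{socle}}
We first work with $R=\CC[\![x_1,\ldots,x_h]\!]$ and a nonzero proper ideal $I=(f_1,\ldots,f_m)$. By Popescu's theorem \cite{Popescu}, $R$ is a filtered colimit of smooth $\CC[x_1,\ldots,x_h]$-algebras $A$, which we may take to be domains. We fix lifts of the $f_j$ to one of them, and only consider the algebras that come after it in the system. For such $A$ we use the following notation:
\begin{itemize}
\item $X=\Spec A$, of dimension $h+s$, and $Z\subset X$ is the zero locus of the lifts of the $f_j$.
\item $V\subset X$ is the smooth subvariety of codimension $h$ defined by $x_1,\ldots,x_h$.
\item $o\in V$ is the image of the closed point of $\Spec R$.
\item $\Lambda\subseteq T^*_oX$ is the kernel of the map $T^*_oX\to\fm/\fm^2$.
\end{itemize}
Note that $\Lambda$ is complementary to the span of $dx_1,\ldots,dx_h$, hence it maps isomorphically onto $T^*_oV$.

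We have no control over $s$, so a bound in terms of $\dim X$ would be useless. The following lemma makes the additional directions harmless.

\begin{lemma}\label{nonchar}
For all sufficiently large $A$ and all $q$, the characteristic variety of $\cH^q_Z(\cO_X)$ contains no nonzero element of $\Lambda$.
\end{lemma}

\begin{proof}
By \cite{Hironaka}, there is a projective birational morphism $\widehat{Y}\to\Spec R$, which is an isomorphism over the complement of $V(I)$, such that $\widehat{Y}$ is regular and integral and $I\cdot\cO_{\widehat{Y}}$ defines a divisor $\sum a_i\widehat{E}_i$ with simple normal crossing support. These data are finitely presented. For $A$ large, they are therefore obtained by base change from a projective morphism $\pi\colon Y\to X$, which is an isomorphism over $U=X\smallsetminus Z$, and from locally principal closed subschemes $E_i\subseteq Y$ whose union $E$ has support $\pi^{-1}(Z)$.

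The map $\widehat{\cO}_{X,o}\to R$ is a surjection of regular local rings. Its kernel is generated by elements $t_1,\ldots,t_s$ whose differentials form a basis of $\Lambda$. Let $y$ be a closed point of $\pi^{-1}(o)$, which we also view as a point of $\widehat{Y}$. The ring
$$\widehat{\cO}_{Y,y}/(t_1,\ldots,t_s)\simeq\widehat{\cO}_{\widehat{Y},y}$$
is regular of dimension $h$. On the other hand, $y$ is a specialization of the image of the generic point of $\widehat{Y}$, which lies in $\pi^{-1}(U)\simeq U$. Thus $y$ lies in the closure of $\pi^{-1}(U)$, and $\dim\cO_{Y,y}\geq h+s$. It follows that $\widehat{\cO}_{Y,y}$ is regular of dimension $h+s$, and that
\begin{itemize}
\item[$(*)$] $t_1,\ldots,t_s$, together with local equations of the $E_i$ passing through $y$, are part of a regular system of parameters of $\widehat{\cO}_{Y,y}$.
\end{itemize}
Since $\pi$ is proper, after replacing $X$ by a neighborhood of $o$ we may assume that $Y$ is smooth and $E$ is a simple normal crossing divisor.

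If $j\colon U\hookrightarrow X$ is the inclusion, then $\mathbf{R}j_*\cO_U\simeq\pi_+\cO_Y(*E)$. The fiber at $y$ of $\Ch(\cO_Y(*E))$ is spanned by the differentials of the equations of the $E_i$ through $y$. By $(*)$, it does not contain $\pi^*\xi$ for any nonzero $\xi\in\Lambda$. Kashiwara's estimate for projective direct images \cite[Theorem~4.2]{Kashiwara} says that a covector $\xi\in T^*_oX$ can be characteristic for a cohomology module of $\pi_+\cO_Y(*E)$ only if $\pi^*\xi\in\Ch(\cO_Y(*E))$ at some point of $\pi^{-1}(o)$. The assertion therefore holds for all $R^aj_*\cO_U$. This suffices, since $\cH^q_Z(\cO_X)$ is a quotient of $R^{q-1}j_*\cO_U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{socle}]
If $(R,\fm)\to(S,\mathfrak{n})$ is a flat local homomorphism with $\fm S=\mathfrak{n}$, then both $N^q_k(f;R)$ and the annihilator of $\fm$ in $H^q_I(R)$ commute with base change to $S$. By faithful flatness, the assertions for $R$ and for $S$ are equivalent. We may thus assume that $R=K[\![x_1,\ldots,x_h]\!]$, for a field $K$. The coefficients of the $f_j$ lie in a countable subfield $K_0\subseteq K$, which embeds in $\CC$. Using the same equivalence twice more, we reduce to the case $K=\CC$. The assertion is clear if $I=0$ or $I=R$, so we are in the setting described above.

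Let $u\in H^q_I(R)$ be annihilated by $\fm$. The \v{C}ech complex commutes with filtered colimits. We can therefore choose $A$ satisfying the conclusion of Lemma~\ref{nonchar}, and such that $u$ is the image of a section $u_A$ of $\cH^q_Z(\cO_X)$ annihilated by $x_1,\ldots,x_h$. Consider the mixed Hodge submodule
$$M=\cH^0_V\big(\cH^q_Z(\cO_X)\big)\subseteq\cH^q_Z(\cO_X).$$
With the notation in \S\ref{scn:smooth}, we have $M=\iota_*\cV$, and $u_A$ is a section of $M_0$. Since $\Lambda$ maps isomorphically onto $T^*_oV$, Lemma~\ref{nonchar} implies that $\Ch(\cV)$ contains no nonzero covector at $o$. After replacing $X$ by an affine neighborhood of $o$, through which the map from $\Spec R$ still factors, we may assume that $V$ is connected and $\cV$ is coherent over $\cO_V$.

Let $L$ be a composition factor of $M$, of weight $w$. We know that $w\geq h+s+q$. If $q<h$, then $\dim\Supp(L)=s<\dim X-q$, so this inequality is strict by Lemma~\ref{support}. In either case, we have
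$$2h+s-w\leq k-1.$$
Since $F_{-1}L=0$ by (\ref{eq:pole}), the symmetry (\ref{eq:symmetry}) gives $F_{k-1}L_0=L_0$. This holds for all composition factors, hence $F_{k-1}M_0=M_0$.

In particular, $u_A$ is a section of $F_{k-1}\cH^q_Z(\cO_X)$, and so $u_A\in N^q_k(f;A)$ by (\ref{eq:pole}). Its image $u$ thus lies in $N^q_k(f;R)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ass}]
Choose generators $f$ of $I$ and put $N=N^q_k(f;R)$, with $k=\max\{h-q,1\}$. Let $\fp$ be an associated prime of $H^q_I(R)$ of height at most $h$. Then $H^q_I(R)_{\fp}$ contains a nonzero element annihilated by $\fp R_{\fp}$. By Theorem~\ref{socle}, applied to $R_{\fp}$, this element lies in $N_{\fp}$. Thus $\fp$ is an associated prime of the finitely generated module $N$, and there are only finitely many of these.
\end{proof}

\end{document}
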